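\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathbf T}
\newcommand{\D}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Bh}{B^\bullet}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\oo}{\infty}
\newcommand{\uipt}{\textsc{uipt}}

\begin{document}
\title[Quenched exponents in random triangulations]
{On quenched critical exponents for site percolation in random triangulations}
\author{Claude}
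\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine critical exponents for site percolation on almost every
sample of the uniform infinite planar triangulation. The critical
cluster of the root reaches distance $r$ with probability
$r^{-5/8+o(1)}$ and has at least $n$ vertices with probability
$n^{-5/28+o(1)}$, and the percolation probability is
$(p-\frac12)^{5/8+o(1)}$. These exponents differ from the
Knizhnik--Polyakov--Zamolodchikov values $\frac12$, $\frac17$ and
$\frac12$, which describe averages over the triangulation. The main new
tool is a quenched Russo--Seymour--Welsh estimate. We combine it with a
decomposition of the peeling process into independent annuli, and with
the scaling limit of Holden and Sun.
\end{abstract}
\maketitle

\section{Introduction}

Percolation on random planar maps is by now understood in considerable
detail, largely thanks to the peeling process. Angel~\cite{angel} used it
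to show that site percolation on the uniform infinite planar
triangulation (\uipt) has threshold $\frac12$, and Angel and
Curien~\cite{ac} found thresholds and exponents for several half-planar
models. For site percolation on half-planar quadrangulations the
threshold was bounded by Bj\"ornberg and Stef\'ansson~\cite{bs} and
computed by Richier~\cite{richier}; see~\cite{bc} for general bipartite
maps. Exponents for triangulations without boundary were obtained
in~\cite{bcm,gms,menard}. They agree with the values predicted from the
triangular lattice by the Knizhnik--Polyakov--Zamolodchikov
(\textsc{kpz}) relation.

All of these exponents are \emph{annealed}: they concern probabilities
averaged over the map as well as the colours. However, a random map is
first of all a graph, and percolation on that graph is governed by the
\emph{quenched} law, in which the map is held fixed. For thresholds one
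can pass between the two laws by monotonicity, as in~\cite{bs}. For
exponents there is no such argument, since an average may be carried by
rare maps. In some other random environments the two kinds of exponent
nevertheless coincide, for example on Galton--Watson
trees~\cite{michelen} and for arm events in Voronoi
percolation~\cite{vanneuville}.

This paper computes quenched exponents for the {\uipt} and shows that
they are \emph{not} the annealed ones. The closest earlier result is the
quenched scaling limit of Holden and Sun~\cite{hs}, on which we rely. It
describes events at a single macroscopic scale, with an error which
tends to zero at an unknown rate. An exponent involves all scales at
once, and a single bad scale could in principle change it. Ruling this
out is the central step of the proof.

\subsection{Problem setting and background}

Our triangulations may have multiple edges but no loops (type II). Let
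$\T$ be the {\uipt}~\cite{as}, with oriented root edge $e_*$ and root
vertex $\rho$. It is almost surely locally finite and one-ended, and it
has no cut vertices. Write $d$ for the graph distance and $B(x,r)$ for
the set of vertices within distance $r\geq0$ of $x$. The \emph{hull}
$A^\bullet$ of a finite set $A$ of vertices consists of the vertices from
which every infinite self-avoiding path meets $A$. We write $\Bh(x,r)$
for the hull of $B(x,r)$, and omit $x$ when $x=\rho$.

Given $\T$, colour the vertices independently, white with probability
$p$ and otherwise black. We write $P_p$ for this conditional law and
$P=P_{1/2}$, while $\PP$ and $\EE$ refer to the joint law of the map and
the colours. Unless stated otherwise $p=\frac12$. Let $\cC$ be the white
cluster of $\rho$. Gorny, Maurel-Segala and
Singh~\cite[Theorem~1]{gms} proved that
\begin{equation}\label{gms}
\PP(|\cC^\bullet|\geq n)\asymp n^{-1/8}.
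\end{equation}
It follows that $\PP(\cC\not\se B(r))=r^{-1/2+o(1)}$, see
Lemma~\ref{annealed}. M\'enard~\cite{menard}, working with the version of
the {\uipt} in which loops are allowed, proved that $\PP(|\cC|\geq n)$ is
of order $n^{-1/7}$ and that the annealed percolation probability is of
order $(p-\frac12)^{1/2}$.

We recall some standard facts~\cite{as,clg}. The number of rooted
triangulations of the $m$-gon with $n$ inner vertices is
\begin{equation}\label{count}
\phi(n,m)=\frac{2^{n+1}(2m-3)!\,(2m+3n-4)!}{(m-2)!^2\,n!\,(2m+2n-2)!}
\underset{n\to\oo}{\sim}C_m\big(\tfrac{27}2\big)^n n^{-5/2},
\end{equation}
where $C_m$ is a constant multiple of $(\frac94)^m(2m-3)!/(m-2)!^2$. The
\emph{Boltzmann triangulation} $\D_m$ of the $m$-gon is obtained by giving
weight $\frac2{27}$ to each inner vertex, and its partition function is
denoted $Z_m$. We have $C_m\sim c\,9^mm^{1/2}$ and
$Z_m\sim c'9^mm^{-5/2}$. Being a local limit of uniformly rooted maps,
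$\T$ satisfies the \emph{mass transport principle}
\begin{equation}
\EE\sum_eF(\T,e_*,e)=\EE\sum_eF(\T,e,e_*).
\end{equation}
Here the sums are over oriented edges, and $F\geq0$ may also depend on
the colours. Accordingly, we let $\vol A\geq|A|$ denote the number of
oriented edges with origin in $A$.

\subsection{Main results}

\begin{theorem}\label{main}
For almost every $\T$,
\begin{align}
P_{1/2}(\cC\not\se B(r))&=r^{-5/8+o(1)}&&\text{as }r\to\oo,\label{arm}\\
P_{1/2}(|\cC^\bullet|\geq n)&=n^{-5/32+o(1)}&&\text{as }n\to\oo,\label{hull}\\
P_{1/2}(|\cC|\geq n)&=n^{-5/28+o(1)}&&\text{as }n\to\oo,\label{size}\\
P_p(|\cC|=\oo)&=(p-\tfrac12)^{5/8+o(1)}&&\text{as }p\downarrow\tfrac12.\label{theta}
\end{align}
\end{theorem}

In the usual notation, the {\uipt} thus has $\beta=\frac58$ and
$\delta=\frac{28}5$ almost surely, whereas the annealed values are
$\beta=\frac12$ and $\delta=7$.

To state the estimate on which the theorem rests, say that a connected
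set of vertices \emph{spans} $[r,R]$ if it meets both $\Bh(r)$ and the
complement of $\Bh(R)$. Let $G(r)$ be the increasing event that some
white cluster spans $[r,4r]$ and no black cluster spans $[r,2r]$, and let
\[
X(r)=-\log_2P(G(r)).
\]

\begin{proposition}\label{rsw}
We have $\sup_{r\in\{1,2,\dots\}}\EE[X(r)^{80/79}]<\oo$.
\end{proposition}

What matters about the power $\frac{80}{79}$ is that it exceeds $1$.

\begin{remark}\label{heuristic}
Here is an informal explanation of the value $\frac58$. Embed $\Bh(r)$
conformally with unit size. The faces at the root then typically have
size $r^{-6}$, so the Euclidean one-arm exponent $\frac5{48}$ gives
$r^{-5/8}$. The annealed probability is dominated by the rare maps for
which these faces are much larger. This large deviation is the mechanism
behind the \textsc{kpz} relation of Duplantier and Sheffield~\cite{ds}.
The corresponding typical scaling on the boundary of half-planar maps was
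found, conditionally on an unproved assumption, by Curien~\cite{curien}.
\end{remark}

\subsection{Outline}

Section~\ref{peeling} uses the peeling process to cut $\T$ into
independent annuli. Section~\ref{crossing} treats crossing probabilities
at one scale and proves Proposition~\ref{rsw}. Theorem~\ref{main} is
proved in Section~\ref{exponents}. The letters $c,C$ denote positive
constants which may change from line to line, and $\|\cdot\|_s$ is the
norm of $L^s(\PP)$. Harris' inequality is only ever applied under the
quenched law.

\section{Peeling process}\label{peeling}

We refer to~\cite{angel,clg} for the following description. The process
starts from the root edge, opened into a $2$-gon. At each step the
revealed region has a simple boundary, of length $\ell$ say, and the
remainder is an independent {\uipt} of the $\ell$-gon. One chooses a
boundary edge and reveals the triangle behind it. With probability
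$q_{-1}g(\ell+1)/g(\ell)$ its third vertex is new. Otherwise the triangle
\emph{swallows} $k$ consecutive boundary vertices on the left or on the
right, beginning with an endpoint of the edge. This has probability
$q_kg(\ell-k)/g(\ell)$ for each side and each $1\leq k\leq\ell-2$. The
enclosed region, which is also revealed, is an independent copy of
$\D_{k+1}$. Here $g(\ell)=9^{-\ell}C_\ell$, so that
$g(\ell+1)/g(\ell)=(2\ell-1)/(2\ell-2)$, and
\begin{equation}\label{qs}
q_{-1}=\tfrac23,\qquad q_k=9^{-k}Z_{k+1}\sim ck^{-5/2},\qquad
q_1=\tfrac18,\qquad\sum_{k\geq1}kq_k=\tfrac13.
\end{equation}
The joint law of the perimeter and volume processes does not depend on how
the edges are chosen.

As long as the swallowed region has the smaller perimeter, the same
formulas describe the peeling of a Boltzmann triangulation, with
$9^{-\ell}Z_\ell$ in place of $g(\ell)$. Replacing $g$ by $1$ gives
i.i.d.\ steps, which we call \emph{free peeling}.

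In \emph{peeling by layers}, the next edge is always the rightmost
boundary edge of the triangle just revealed, and the first edge has right
endpoint $\rho$. By induction, the distances from $\rho$ to the boundary
vertices, read rightwards from the peeling edge, are non-decreasing and
differ by at most $1$. If the process is started from a polygon, the same
holds for distances from that polygon.

\begin{lemma}\label{coupling}
For each $\eta>0$ there is $\delta>0$ such that the following holds for
large $m$ and any rule for choosing edges. Starting from perimeter $m$,
the first $\delta m^{3/2}$ steps of the {\uipt}, Boltzmann and free
peelings can be coupled so that, with probability at least $1-\eta$, they
agree and the perimeter stays within $\eta m$ of $m$. For peeling by
layers we may also require that they reveal all faces at the vertices
within distance $\delta\sqrt m/20$ of the initial boundary.
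\end{lemma}

\begin{proof}
The free perimeter is a centred random walk attracted to a $3/2$-stable
law. Given $\eta'>0$ and $\delta$ small, it stays within $\eta'm$ of $m$
with probability at least $1-\eta'$. On such trajectories the densities of
the other two laws telescope, and equal $1+O(\eta')+o(1)$. For the last
statement, with high probability at least $\delta m^{3/2}/9$ of the steps
swallow one vertex to the right. Each of these removes a vertex of the
current layer, and a layer has at most $2m$ vertices.
\end{proof}

\subsection{Independent annuli}

Peel $\T$ by layers, and let $\tau(\ell)$ be the first time that the
perimeter equals $\ell$. This is finite, since the perimeter is unbounded
and only increases by steps of size $1$. For $j\geq1$, let $H_j$ be the
set of vertices revealed at time $\tau(2^j)$, let $\Gamma_j\se H_j$ be the
boundary, and let $U_j$ be the unrevealed triangulation, including
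$\Gamma_j$. Thus $H_1=\Gamma_1$ consists of the ends of $e_*$. Let $\cA_j$
be the region revealed between times $\tau(2^j)$ and $\tau(2^{j+1})$, with
the two peeling edges marked. The perimeter at time $\tau(2^j)$ is
deterministic and the rule has no memory. Hence \emph{the annuli
$\cA_1,\cA_2,\dotsc$ are independent}, and $U_j$ is independent of
$\cA_1,\dots,\cA_{j-1}$.

Let $r_j=d(\rho,\Gamma_j)$, and let $w_j=d(\Gamma_j,\Gamma_{j+1})$, which
is a function of $\cA_j$. Then
\begin{equation}\label{sandwich}
\Bh(r_j-1)\se H_j\setminus\Gamma_j,\qquad H_j\se\Bh(r_j+1),\qquad
0\leq r_{j+1}-r_j-w_j\leq1.
\end{equation}

\begin{lemma}\label{upper}
The variables $2^{-3j/2}\tau(2^j)$ and $2^{-j/2}r_j$ have exponential
tails, uniformly in $j$. Moreover $\|\,|H_j|\,\|_{4/3}\leq C4^j$.
\end{lemma}

\begin{proof}
Let $\ell=2^j$. Both families are tight by~\cite[Theorems~1 and~2]{clg},
which give non-degenerate limits for the perimeter after $n$ steps,
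divided by $n^{2/3}$, and after $r$ layers, divided by $r^2$. Suppose that
at a stopping time before $\tau(\ell)$ the perimeter is $m$. The rest of
the exploration up to $\tau(\ell)$ is then distributed as the exploration
between $\tau(m)$ and $\tau(\ell)$. So the additional time and radius are
stochastically at most $\tau(\ell)$ and $r_j+1$. Iterating gives
exponential tails.

By~\eqref{count}, increasing $m$ by $1$ multiplies $\phi(n,m)/C_m$ by
\[
\frac49\cdot\frac{(2m+3n-2)(2m+3n-3)}{(2m+2n)(2m+2n-1)}\leq1.
\]
Hence $\D_m$ has $n$ inner vertices with probability at most
$Cm^3n^{-5/2}$, and for $s\in\{1,\frac43\}$ their number has $s$th moment
at most $Cm^{2s}$. By~\eqref{qs}, the number of vertices added in a step
before $\tau(\ell)$ therefore has conditional $s$th moment at most
$C\ell^{2s-3/2}$. The compensator of the volume is thus at most
$C\ell^{1/2}\tau(\ell)$. By the von Bahr--Esseen inequality~\cite{vbe}, its
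martingale part has $\frac43$th moment at most
$C\ell^{7/6}\EE\tau(\ell)\leq C\ell^{8/3}$.
\end{proof}

\subsection{Percolation in the annuli}

For $j\leq k$, let $W(j,k)$ be the event that there is a path from
$\Gamma_j$ to $\Gamma_k$ whose vertices, except the first, are white and
lie in $H_k\setminus H_j$. Define
\[
\Phi(j,k)=-\log_2P(W(j,k)),\qquad
\pi(r,R)=P(\text{a white cluster spans }[r,R]).
\]
We write $\pi_x(r,R)$ when the balls are centred at $x$. Note that
$\Phi(j,k)$ is a function of $\cA_j,\dots,\cA_{k-1}$. For $i<j<k$, the
event $W(i,k)$ implies $W(i,j)$ and $W(j,k)$, which depend on disjoint sets
of colours. Hence
\begin{equation}\label{super}
\Phi(i,k)\geq\Phi(i,j)+\Phi(j,k).
\end{equation}

We will use planar duality in the following form. An \emph{interface} is
a maximal dual path or cycle crossing only edges whose ends have different
colours.

\begin{lemma}\label{tree}
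Let $A,A'$ be connected sets of vertices in a coloured triangulation of
the plane, or of a polygon with monochromatic boundary. Suppose that no
black cluster meets both. Then either
\begin{enumerate}
\item exactly one white cluster meets both, and it meets every path from
$A$ to $A'$; or
\item no cluster meets both, some interface separates $A$ from $A'$, and
some black cluster meets every path from $A$ to $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every interface disconnects the surface, so the clusters form a tree whose
edges are the interfaces. The clusters meeting $A$ form a subtree, as do
those meeting $A'$. Their intersection is connected and has no black node,
so it is a single node or empty. A path from $A$ to $A'$ projects to a walk
between the two subtrees. This walk visits the common node in the first
case, and crosses an edge separating the subtrees in the second.
\end{proof}

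In particular, on $G(r)$ all white paths spanning $[r,2r]$ belong to one
cluster, which separates $\Bh(r)$ from infinity.

\section{Crossing probabilities}\label{crossing}

\subsection{Boltzmann triangulations}

Let $(\overline\DD,d_h,\mu_h)$ be the $\sqrt{8/3}$-Liouville quantum gravity
disc of unit perimeter, parametrised by the closed unit disc and suitably
normalised. The metric $d_h$ induces the Euclidean topology. The finite
measure $\mu_h$ has full support and does not charge the boundary. The
following is~\cite[Theorem~1.6]{hs}, after Skorokhod representation. It
includes the convergence of the maps themselves, proved in~\cite{ahs}.

\begin{theorem}[Holden and Sun]\label{HS}
Fix $k$. Let $\omega_1,\dots,\omega_k$ be conditionally independent critical
colourings of $\D_m$ with black boundary. Divide distances by $\sqrt m$ and
give each vertex mass $m^{-2}$. These objects can be coupled, and embedded
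isometrically in a common space, so that almost surely as $m\to\oo$:
\begin{enumerate}
\item $\D_m\to(\overline\DD,d_h)$ in the Hausdorff sense, the measures
converge weakly to $\mu_h$, and the boundary, parametrised in proportion to
length, converges uniformly to a parametrisation of $\partial\DD$;
\item the interfaces of $\omega_i$ converge to a family of loops
$\Lambda_i$, in that every loop of either family with diameter above a fixed
level is uniformly close to a loop of the other.
\end{enumerate}
Here $\Lambda_1,\dots,\Lambda_k$ are independent conformal loop ensembles
$\mathrm{CLE}_6$ in $\DD$, independent of $h$.
\end{theorem}

One embedding serves for all $i$, because an isometry of $d_h$ which fixes
the boundary pointwise is the identity. Indeed, compact groups of
homeomorphisms of the disc are conjugate to subgroups of
$O(2)$~\cite{kolev}.

We need two known facts about the limit. For $z\in\DD$ and $0<a<b\leq\oo$,
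let $\psi(z;a,b)$ be the probability that no $\mathrm{CLE}_6$ loop contained
in $\{w:a<|w-z|<b\}$ has non-zero winding number about $z$. Then
\begin{equation}\label{cle}
\psi(0;a,1)<1\ \text{ for }a<1,\qquad
\psi(z;a,b)=a^{5/48+o(1)}\ \text{ as }a\to0.
\end{equation}
On the triangular lattice the corresponding event is that an arm of one of
the two colours crosses the annulus, by Lemma~\ref{tree}. So~\eqref{cle}
follows from the Russo--Seymour--Welsh theorem, the one-arm
exponent~\cite{lsw} and the convergence of lattice interfaces to
$\mathrm{CLE}_6$~\cite{cn}.

Secondly, if $z$ is sampled from the normalised measure $\mu_h$, then almost
surely
\begin{equation}\label{lqg}
d_h(z,w)=|w-z|^{1/6+o(1)}\quad\text{as }w\to z.
\end{equation}
Indeed, near $z$ the law of $h$ is absolutely continuous with respect to
that of a Gaussian free field plus $-\gamma\log|\cdot-z|$, where
$\gamma=4/\sqrt6$~\cite[Section~3.3]{ds}. For such a field, both the
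distance across $\{a\leq|w-z|\leq2a\}$ and the diameter of this annulus are
$a^{\xi(Q-\gamma)+o(1)}$, where $\xi=\gamma/4$ and $Q=2/\gamma+\gamma/2$;
see~\cite[Section~3]{dfgps}, and~\cite{gm} for the identification of the
metric. Finally $\xi(Q-\gamma)=\frac16$.

In $\D_m$ we define hulls and $\pi_x$ with the boundary in the role of
infinity.

\begin{lemma}\label{disc}
Let $\delta,\eta>0$.
\begin{enumerate}
\item There is $M$ such that for large $m$, with probability at least
$1-\eta$, the quenched probability of a white path in $\D_m$ from a
neighbour of the boundary to distance $\delta\sqrt m$ from the boundary is
at most $1-1/M$.
\item Let $x$ be a uniform vertex of $\D_m$. With probability tending to $1$
as $m\to\oo$ and then $s\to0$, either
$d(x,\partial\D_m)\leq3\delta\sqrt m$, or
\[
s^{5/8+\eta}\leq\pi_x(sR,R)\leq s^{5/8-\eta}\quad
\text{for all }R\in[\delta\sqrt m,2\delta\sqrt m].
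\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the coupling of Theorem~\ref{HS}, extended so that $x$ converges to a
point $z$ sampled from $\mu_h$, and begin with two observations.

The first relates separation to winding. Send each vertex of $\D_m$ to a
nearest point of $\overline\DD$ in the common space, and extend affinely over
the triangles to a continuous map $f_m$. Fix $c>0$. Let $y$ be a vertex at
distance at least $c\sqrt m$ from the boundary and from an interface $I$. For
large $m$, the image under $f_m$ of the side of $I$ not containing $y$ avoids
$f_m(y)$. If this side is the inner one, $f_m(I)$ therefore has winding number
$0$ about $f_m(y)$. If it is the outer one, $f_m(I)$ has the same winding
number as $f_m(\partial\D_m)$, namely $\pm1$. So $I$ separates $y$ from the
boundary if and only if $f_m(I)$ winds about $f_m(y)$. In that case the
rescaled diameter of $I$ is bounded below.

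The second observation is from~\cite{hs}. The fraction of $i\leq k$ for which
an event occurs approximates its conditional probability, with variance at
most $1/k$. Suppose that an event for $\Lambda_i$ implies, for all large $m$,
an event for $\omega_i$. Then the quenched probability of the latter is at
least the probability of the former given $(h,z)$, up to an error which
vanishes in probability as $m\to\oo$ and then $k\to\oo$.

For (1), choose $a=a(h)<1$ so that $\{|w|<a\}$ contains all points at
$d_h$-distance at least $\delta/2$ from $\partial\DD$. A loop in
$\{a<|w|<1\}$ which winds about $0$ winds about all these points, so the
corresponding interface blocks the white paths in question. Now use
$\psi(0;a,1)<1$.

For (2) we may assume that $d_h(z,\partial\DD)\geq3\delta$. Choose $b>0$ so
that $d_h(z,w)<\delta/2$ whenever $|w-z|\leq b$, and let
$a_\pm=s^{6\mp\eta}$. By~\eqref{lqg}, for small $s$,
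\[
|w-z|\leq a_-\Rightarrow d_h(z,w)<\tfrac12s\delta,\qquad
|w-z|\geq a_+\Rightarrow d_h(z,w)>3s\delta.
\]
If a loop of $\Lambda_i$ in $\{a_+<|w-z|<b\}$ winds about $z$, then for large
$m$ no cluster of $\omega_i$ spans $[2s\delta\sqrt m,\delta\sqrt m]$ around
$x$. If no loop in $\{|w-z|>a_-\}$ winds about $z$, then for large $m$ no
interface separates $B(x,s\delta\sqrt m)$ from the boundary. By
Lemma~\ref{tree}, a cluster of some colour then spans
$[s\delta\sqrt m,2\delta\sqrt m]$. These spanning events do not involve the
boundary colours, so colour symmetry applies. Up to vanishing errors we get
\[
\tfrac12\psi(z;a_-,\oo)\leq\pi_x(sR,R)\leq\psi(z;a_+,b),
\]
and~\eqref{cle} completes the proof.
\end{proof}

\subsection{Good annuli}

Call $\cA_j$ \emph{$M$-good} if $P(W(j,j+1))\leq1-1/M$, if
$w_j\geq2^{j/2}/M$, and if at least $4^j/M$ vertices of $\cA_j$ lie within
distance $w_j$ of $\Gamma_j$.

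\begin{lemma}\label{good}
\leavevmode
\begin{enumerate}
\item For each $\eta>0$ there is $M$ such that $\cA_j$ is $M$-good with
probability at least $1-\eta$ for all large $j$.
\item Let $\ell_m=o(m)$. In the {\uipt} of the $m$-gon, the largest distance
between two vertices at most $\ell_m$ steps apart along the boundary is
$o(\sqrt m)$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{coupling}, with probability as close to $1$ as we like, a
neighbourhood of width $c\sqrt m$ of the boundary is the same in the {\uipt}
of the $m$-gon as in $\D_m$. For $m=2^j$ it is moreover contained in $\cA_j$.
Part (1) follows from Lemma~\ref{disc}(1) and the full support of $\mu_h$.
Part (2) follows from the uniform convergence of the boundary curve.
\end{proof}

Independence turns these qualitative statements into quantitative ones.

\begin{lemma}\label{tails}
For each $\kappa>0$ there are $M\geq2$ and $C$ such that, for all $j\geq1$,
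$\delta>0$ and $0<u\leq t$,
\begin{align}
\PP(r_j+1\leq\delta2^{j/2})&\leq C\delta^\kappa,\label{t1}\\
\PP(|B(u)|\leq\delta u^4)&\leq C\delta^\kappa,\label{t2}\\
\PP(\pi(u,t)>1-1/M)&\leq C(u/t)^\kappa.\label{t3}
\end{align}
Moreover, for $t\geq1$,
\begin{equation}\label{t4}
\|\vol\Bh(t)\|_{4/3}\leq Ct^4.
\end{equation}
\end{lemma}

\begin{proof}
For any $\eta>0$ and $M$ large, the probability that none of $n$ given annuli
is $M$-good is at most $C\eta^n$. In each of the first three cases it therefore
suffices to exhibit $c\log(1/\delta)-C$ annuli, with $c$ absolute, none of which
can be good.

In~\eqref{t1} we may assume $\delta2^{j/2}\geq1$, and take the $i<j$ with
$2^{i/2}\geq M\delta2^{j/2}$. In~\eqref{t2} we may assume $\delta u^4\geq1$, and
take the $i$ with $M\delta u^4<4^i\leq\delta^{1/2}u^4$. By Lemma~\ref{upper},
except with probability $C\delta^\kappa$ they all satisfy $r_{i+1}+1\leq u$, and
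a good one would give $|B(u)|>\delta u^4$. In~\eqref{t3} we may assume $u\geq1$,
since otherwise $\pi(u,t)\leq\frac12$. Put $\delta=u/t$ and take the $i$ with
$\delta^{-1/3}u\leq2^{i/2}\leq\delta^{1/3}t$. By~\eqref{t1} and
Lemma~\ref{upper}, except with probability $C\delta^\kappa$ they all satisfy
$u<r_i$ and $r_{i+1}+1\leq t$, so that $\pi(u,t)\leq P(W(i,i+1))$.

Finally, if $r_j>t$ then $\vol\Bh(t)\leq6|H_j|$ by Euler's formula. Choosing
$j_0$ with $2^{j_0/2}\asymp t$, we get
\[
\vol\Bh(t)\leq6|H_{j_0}|+6\sum_{j\geq j_0}|H_{j+1}\setminus H_j|\,
\mathbf 1_{\{r_j\leq t\}}.
\]
The two factors in each term are independent, so~\eqref{t4} follows from
Lemma~\ref{upper} and~\eqref{t1}.
\end{proof}

By mass transport, H\"older's inequality, \eqref{t2} and~\eqref{t4}, we also have
for all $\eta,\kappa>0$ that
\begin{equation}\label{uniform}
\PP\big(|B(x,r/3)|\leq r^{4-\eta}\text{ for some }x\in B(r)\big)=O(r^{-\kappa}).
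\end{equation}

\subsection{Proof of Proposition~\ref{rsw}}

We cover a shell by small balls, each of which is surrounded by a white circuit
with probability at least $1/M$. Coverings by good annuli are familiar from the
study of Liouville metrics, e.g.~\cite{gm}. Here the balls must shrink near the
bottlenecks of $\T$, and we count them by mass transport.

For $r<16$ it suffices to note that $X(r)\leq|B(4r+1)|$. Let $r\geq16$, take $M$
from Lemma~\ref{tails} with $\kappa=48$, and let
$S=\{x:r\leq d(\rho,x)\leq4r+1\}$. In this proof $t$ and $u$ denote integer
powers of $2$. For $x\in S$, let $t(x)$ be the largest $t\leq r/256$ such that
$\rho\notin\Bh(x,8t)$. Let $u(x)$ be the largest $u\leq t=t(x)$ such that
\begin{equation}\label{udef}
|B(x,u)|\geq u^5/t\qquad\text{and}\qquad\pi_x(2u,8t)\leq1-1/M.
\end{equation}
Since $\Bh(x,0)=\{x\}$, both exist and are at least $\frac1{16}$.

Choose $x_1,\dots,x_N\in S$ successively, each maximising $u(x)$ among the points
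not covered by the previous balls $B(x_i,2u_i)$, until $S$ is covered. Here
$u_i=u(x_i)$, and similarly $t_i=t(x_i)$. The balls $B(x_i,u_i)$ are disjoint. Let
$E$ be the event that for no $i$ does a black cluster span $[2u_i,8t_i]$ around
$x_i$. By colour symmetry and Harris' inequality, $P(E)\geq M^{-N}$.

We claim that $E\se G(r)$. On $E$, a black cluster containing a vertex $v\in S$
lies in $\Bh(x_i,8t_i)$ for some $i$ with $d(v,x_i)\leq2t_i$. A black cluster
spanning $[r,2r]$ would contain a vertex $v$ at distance $r$ from $\rho$, and so
would lie in $\Bh(r+10t_i)\se\Bh(2r)$, which is absurd. If no white cluster
spanned $[r,4r]$, then by Lemma~\ref{tree} some black cluster would meet every
path spanning $[r,4r]$. One such path is a piece of a geodesic contained in $S$,
so this cluster would lie in some $\Bh(x_i,8t_i)$. As the cluster separates $\rho$
from infinity, we would get $\rho\in\Bh(x_i,8t_i)$, contrary to the choice of
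$t_i$. This proves the claim, and thus $X(r)\leq N\log_2M$.

Let $V_{u,t}$ be the number of vertices in the union of those $B(x_i,u_i)$ for
which $(u_i,t_i)=(u,t)$. By~\eqref{udef},
\begin{equation}\label{Nsum}
N\leq\sum_{u\leq t\leq r/256}t\,u^{-5}\,V_{u,t}.
\end{equation}
Let $z$ be counted by $V_{u,t}$. Then $r/2\leq d(\rho,z)\leq5r$. If
$2t\leq r/256$, maximality of $t$ gives $\rho\in\Bh(z,17t)$. Otherwise
$d(\rho,z)\leq2560t$. In both cases $\rho\in\Bh(z,2560t)$. If $u<t$,
then~\eqref{udef} fails for $2u$, whence
\[
|B(z,u)|<32u^5/t\qquad\text{or}\qquad\pi_z(5u,7t)>1-1/M.
\]
For $z=\rho$ this event has probability at most $C(u/t)^{48}$. Mass transport,
H\"older's inequality and~\eqref{t4} give, also when $u=t$,
\begin{equation}\label{V1}
\EE V_{u,t}\leq Ct^4(u/t)^{12}.
\end{equation}

Next suppose that $2t\leq r/256$. The ball $B(r/4)$ is disjoint from $B(z,17t)$
and meets its hull, so it is contained in that hull. Hence
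\[
V_{u,t}\leq|B(5r)|\mathbf 1_{\{|B(r/4)|\leq r^2t^2\}}
+\big|\{z:\rho\in\Bh(z,17t),\ |\Bh(z,17t)|>r^2t^2\}\big|.
\]
The first term has mean at most $Cr^4(t/r)^{24}$. By mass transport, the second
has mean at most $\EE[Y;Y>r^2t^2]\leq(rt)^{-2/3}\EE Y^{4/3}$, where
$Y=\vol\Bh(17t)$. Thus
\begin{equation}\label{V2}
\EE V_{u,t}\leq Ct^4(t/r)^{2/3}.
\end{equation}
For the largest value of $t$ this is already contained in~\eqref{V1}.

The geometric mean of~\eqref{V1} and~\eqref{V2} is
$\|V_{u,t}\|_1\leq Ct^4(u/t)^6(t/r)^{1/3}$. Also $\|V_{u,t}\|_{4/3}\leq Cr^4$,
since $V_{u,t}\leq|B(5r)|$. Interpolating,
\[
tu^{-5}\|V_{u,t}\|_{80/79}
\leq tu^{-5}\|V_{u,t}\|_1^{19/20}\|V_{u,t}\|_{4/3}^{1/20}
\leq C(u/t)^{7/10}(t/r)^{7/60}.
\]
Summing in~\eqref{Nsum} gives $\|N\|_{80/79}\leq C$. \qed

\section{The critical exponents}\label{exponents}

By Lemmas~\ref{upper} and~\ref{tails}, Proposition~\ref{rsw} and the
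Borel--Cantelli lemma, almost surely
\begin{gather}
2^{j/2}/j\leq r_j\leq j2^{j/2}\quad\text{for all large }j,\label{as1}\\
|B(r)|=r^{4+o(1)},\qquad\vol\Bh(r)=r^{4+o(1)},\qquad X(2^i)=o(i).\label{as2}
\end{gather}

\subsection{Proof of (\ref{arm}) and (\ref{hull})}

Fix $\alpha\in(1,\frac{80}{79})$. We first show that~\eqref{super} is nearly an
equality.

\begin{lemma}\label{glue}
There are random variables $D_j$ with $\sup_j\|D_j\|_\alpha<\oo$ such that
$\Phi(j,j+1)\leq D_j$ and, for $i<j<k$,
\[
\Phi(i,k)\leq\Phi(i,j)+\Phi(j,k)+D_j.
\]
\end{lemma}

\begin{proof}
Let $a,\dots,b$ be the integers $n\geq0$ with
$r_j/8\leq2^n\leq2(r_{j+1}+2)$, and put $D_j=1+\sum_{n=a}^bX(2^n)$. By
Lemma~\ref{upper} and~\eqref{t1}, $\PP(a\leq n\leq b)\leq C2^{-|n-j/2|}$. The
moment bound follows from Proposition~\ref{rsw} and H\"older's inequality.

Suppose that $\rho$ is white and that $G(2^a),\dots,G(2^b)$ occur. This increasing
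event has quenched probability at least $2^{-D_j}$. By Lemma~\ref{tree}, a single
white cluster $\cK$ spans $[2^a,2^{b+2}]$ and contains every white path spanning
$[2^n,2^{n+1}]$ for some $a\leq n\leq b$. If $a=0$ then $\rho\in\cK$, and otherwise
$2^{a+2}<r_j$. Also $2^b>r_{j+1}+2$. By~\eqref{sandwich}, $W(j,j+1)$ occurs.

Suppose that $W(i,j)$ and $W(j,k)$ also occur. If $\cK$ misses $H_i$, then
$a\geq1$ and $r_i\leq2^a$. The white path given by $W(i,j)$ then spans
$[2^{a+1},2^{a+2}]$, so $\cK$ contains a neighbour of $\Gamma_i$. Next, $\cK$ meets
$U_k$. Otherwise we would have $r_k\geq2^{b+2}$, and the white path given by
$W(j,k)$ would span $[2^b,2^{b+1}]$ and so belong to $\cK$. Hence $W(i,k)$ occurs,
and Harris' inequality gives the result.
\end{proof}

Split $[j,j+n]$ into about $\sqrt n$ blocks of length about $\sqrt n$. The values
of $\Phi$ on the blocks are independent, with $L^\alpha$ norms $O(\sqrt n)$, and
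their sum differs from $\Phi(j,j+n)$ by $O(\sqrt n)$ in $L^\alpha$. By the von
Bahr--Esseen inequality, uniformly in $j$,
\begin{equation}\label{conc}
\|\Phi(j,j+n)-\EE\Phi(j,j+n)\|_\alpha\leq Cn^{(1+1/\alpha)/2}.
\end{equation}
It remains to find the mean. We read it off inside a swallowed Boltzmann
triangulation.

\begin{lemma}\label{mean}
$\displaystyle\lim_{n\to\oo}\limsup_{j\to\oo}
\big|\tfrac1n\EE\Phi(j-n,j)-\tfrac5{16}\big|=0$.
\end{lemma}

\begin{proof}
Let $m=2^j$, and follow the peeling from time $\tau(m)$ until the perimeter leaves
$[0.9m,1.1m]$. By Lemma~\ref{coupling} the expected number of steps is at least
$cm^{3/2}$. Each step has conditional probability at least $cm^{-3/2}$ of swallowing
a polygon with perimeter $m'\in(m/4,m/2]$, and such a step is the last. So with
probability at least $c$, the annulus $\cA_j$ contains such a polygon $\D$, which
given $m'$ is a copy of $\D_{m'}$.

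By Theorem~\ref{HS}, we can fix $K$ large and $\delta$ small so that the following
has conditional probability at least $\frac34$. The polygon $\D$ has diameter at
most $K\sqrt m$ and at least $m^2/K$ vertices, and at least half of these are
further than $3\delta\sqrt{m'}$ from its boundary. Let $R=\delta\sqrt m$ and
\[
\Psi(x)=-\log_2\pi_x(2^{-n/2}R,R).
\]
For the vertices just mentioned, $\Psi(x)$ is the same in $\D$ as in $\T$. Fix
$\eta>0$. By Lemma~\ref{disc}(2), Markov's inequality and Lemma~\ref{upper}, for
large $n$ and then large $j$,
\begin{equation}\label{many}
\EE\big|\{x\in B(2K\sqrt m):|\Psi(x)-\tfrac5{16}n|\leq\eta n\}\big|\geq cm^2,
\end{equation}
where $c$ does not depend on $n$.

On the other hand, let $L=\lceil\sqrt n\rceil$. By~\eqref{sandwich},
Lemma~\ref{upper} and~\eqref{t1}, with probability tending to $1$ as $j\to\oo$ and
then $n\to\oo$,
\[
\Phi(j-n+L,j-L)\leq\Psi(\rho)\leq\Phi(j-n-L,j+L).
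\]
The variable $\Phi(j-n,j)$ lies between the same bounds, whose difference has mean
$O(L)$ by Lemma~\ref{glue}. Call $x$ \emph{atypical} if
$|\Psi(x)-\EE\Phi(j-n,j)|>\eta n$. By~\eqref{conc}, the probability that $\rho$ is
atypical tends to $0$ in the same double limit. By mass transport and~\eqref{t4},
the expected number of atypical vertices in $B(2K\sqrt m)$ is at most
$Cm^2\,\PP(\rho\text{ is atypical})^{1/4}$. So the vertices counted
in~\eqref{many} cannot all be atypical, which means that
$|\EE\Phi(j-n,j)-\frac5{16}n|\leq2\eta n$.
\end{proof}

Cutting $[1,k]$ into blocks of a large fixed length, we deduce from~\eqref{super}
and Lemmas~\ref{glue} and~\ref{mean} that $\EE\Phi(1,k)/k\to\frac5{16}$.
By~\eqref{conc} and the Borel--Cantelli lemma, $\Phi(1,k)/k\to\frac5{16}$ almost
surely along $k=i^A$ for a large integer $A$, and hence along all $k$ by
monotonicity. Now
\[
\pi(0,r_k+1)\leq P(W(1,k))\leq4\pi(0,r_k-1),
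\]
so~\eqref{as1} gives, almost surely,
\begin{equation}\label{hullarm}
P(\cC\not\se\Bh(r))=\pi(0,r)=r^{-5/8+o(1)}.
\end{equation}

If $\Bh(r)$ contained a vertex $x$ at distance $r'=\lceil r^{1+\eta}\rceil$ from
$\rho$, it would contain $B(x,r'/3)$. By~\eqref{uniform} and~\eqref{as2}, this
almost surely fails for large $r$. Thus $B(r)\se\Bh(r)\se B(r^{1+\eta})$
eventually, and~\eqref{arm} follows. For $r$ a power of $2$, Lemma~\ref{tree} and
Harris' inequality give
\[
P(|\cC^\bullet|\geq|B(r)|)\geq\pi(0,2r)2^{-X(r)},\qquad
P(|\cC^\bullet|>|\Bh(r)|)\leq\pi(0,r).
\]
Together with~\eqref{as2} and~\eqref{hullarm}, this proves~\eqref{hull}. \qed

\subsection{Proof of (\ref{size})}

The number of vertices in a large cluster is a sum over many positions, and is
therefore governed by the \emph{annealed} arm exponent. We will see that a cluster
of radius $r$ has about $r^{4-1/2}$ vertices, which explains the value
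$\frac5{28}=\frac58\big/\frac72$. Let $a_k=\PP(W(1,k))$.

\begin{lemma}\label{annealed}
We have $a_k=2^{-k/4+o(k)}$ and $\PP(\cC\not\se B(r))=r^{-1/2+o(1)}$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and take $M$ large. Except with probability $O(2^{-k})$, there are two
$M$-good annuli $\cA_{i'},\cA_i$ with $(1-\eta)k\leq i'<i<k$. Suppose that both ends
of $e_*$ are white, that $W(1,k)$ occurs, and that the black version of $W(i,i+1)$
does not. Then $\cC^\bullet\supseteq H_i$ by Lemma~\ref{tree}, and
$|H_i|\geq4^{i'}/M$. By Harris' inequality and~\eqref{gms},
\[
a_k\leq C2^{-k}+4M\,\PP(|\cC^\bullet|\geq4^{(1-\eta)k}/M)\leq C2^{-(1-\eta)k/4}.
\]
Let $J$ be the largest $j$ for which $W(1,j)$ occurs, so that
$\cC^\bullet\se H_{J+1}$. By independence of the annuli,
$\EE[|H_{J+1}|;J<k]\leq2+C\sum_{i<k}4^ia_i$. Hence
\begin{equation}\label{HJ}
\PP(|H_{J+1}|\geq n,\ J<k)\leq2^{7k/4+o(k)}/n.
\end{equation}
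Taking $n=2^{(2+\eta)k}$ and comparing with~\eqref{gms} gives
$a_k\geq c2^{-(2+\eta)k/8}$. This proves the first statement, and
with~\eqref{t1} it gives the lower bound in the second.

For the upper bound let $r$ be an integer, and choose $k$ with
$2^{k/2}\asymp r^{1-\eta}$. If $J<k$, $r_k+1<r/2$ and $\cC$ contains a vertex $x$ at
distance $r$ from $\rho$, then $B(x,r/3)\se H_{J+1}$. By Lemma~\ref{upper},
\eqref{uniform} and~\eqref{HJ},
\[
\PP(\cC\not\se B(r))\leq a_k+O(r^{-1})+2^{7k/4+o(k)}r^{-4+\eta}
\leq r^{-(1-\eta)/2+o(1)}.\qedhere
\]
\end{proof}

We can now prove the upper bound in~\eqref{size}. Let $\cC_x$ be the white cluster
of $x$, and let $\Sigma_r=\sum_{x\in B(2r)}P(\cC_x\not\se B(x,r/3))$. By mass
transport and Lemma~\ref{annealed},
\[
\EE[\Sigma_r;\ \vol B(4r)\leq r^{4+\eta}]\leq r^{7/2+\eta+o(1)}.
\]
So almost surely $\Sigma_r\leq r^{7/2+o(1)}$ along powers of $2$. Colours in
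disjoint balls are independent. Hence for $r\geq8$ the quenched mean of
$|\cC\cap B(2r)\setminus B(r)|$ is at most $P(\cC\not\se B(r/3))\,\Sigma_r$.
By~\eqref{arm}, the quenched mean of $|\cC\cap B(r)|$ is thus at most
$r^{7/2-5/8+o(1)}$, and
\[
P(|\cC|\geq r^{7/2})\leq P(\cC\not\se B(r))+P(|\cC\cap B(r)|\geq r^{7/2})
\leq r^{-5/8+o(1)}.
\]

For the lower bound we use a second moment argument. It needs estimates up to
constants, which we obtain by choosing the scales carefully. Call $k$ a
\emph{record} if
\begin{equation}\label{record}
a_j\leq2^{(k-j)/3}a_k\quad\text{for all }j\leq k.
\end{equation}
The sequence $\log_2(2^{k/3}a_k)=k/12+o(k)$ has increments at most $\frac13$, and
its running maximum increases only at records. So for each $\eta>0$ and large
$k_0$, there are at least $\eta k_0/5$ records in $[k_0,(1+\eta)k_0]$.

\begin{lemma}\label{second}
There are $c,\delta>0$ such that, for each large record $k$, there is a power of two
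$R\asymp2^{k/2}$ for which the following holds with probability at least $c$. There
are at least $c4^ka_k$ oriented edges whose origin $x$ satisfies
\[
3\delta R<d(\rho,x)\leq R,\qquad|B(x,\delta R)|\geq c4^k,\qquad
\cC_x\not\se\Bh(x,8R).
\]
\end{lemma}

\begin{proof}
Let $\QQ=\PP(\,\cdot\mid W(1,k))$. Since $W(1,j)$ is independent of the uncoloured
map $U_j$, \eqref{record} shows that the law of $U_j$ under $\QQ$ has density at most
$2^{(k-j)/3}$. By Lemma~\ref{upper}, the $L^4(\QQ)$ norm of $w_j+1$ is then at most
$C2^{k/2-5(k-j)/12}$. Summing, the same bound holds for $r_j+1$. Similarly the
$\QQ$-mean of $|H_k|$ is at most $C4^k$. Put $s_j=K2^{k/2-(k-j)/3}$. For $K$ large,
with $\QQ$-probability at least $\frac34$,
\begin{equation}\label{m1}
r_j+1\leq s_j\ \text{ for all }j\leq k,\qquad|H_k|\leq K4^k.
\end{equation}
We claim that $R$, $\delta$ and $c$ can be chosen so that, with $\QQ$-probability at
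least $\frac12$, we have in addition
\begin{equation}\label{m2}
r_k>8R,\qquad|B(R)\setminus B(3\delta R)|\geq c4^k,\qquad|B(\delta R)|\geq c4^k.
\end{equation}
Indeed, for $i=k-O(1)$ and $M$ large, $\cA_i$ is $M$-good with $\QQ$-probability close
to $1$. Use this first for $i=k-1$, which determines $R$. Use it next for $i-1$ and
$i$, where $s_{i+1}\leq R$, which determines $\delta$. Use it finally for an $i$ with
$s_{i+1}\leq\delta R$.

Any oriented edge $e$ can serve as the root of the peeling by layers, and we write
$H_j(e)$ and $W_e(1,j)$ for the resulting objects. Call $e$ \emph{marked} if both its
ends are white, $W_e(1,k)$ occurs, and~\eqref{m1} and~\eqref{m2} hold with root $e$.
Then $e_*$ is marked with probability at least $a_k/8$. Let $N$ be the number of
marked edges with origin in $B(R)\setminus B(3\delta R)$. These edges have the
required properties, and $\EE N\geq c4^ka_k$ by mass transport. By the Paley--Zygmund
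inequality it suffices to show that $\EE N^2\leq C(4^ka_k)^2$.

By mass transport, $\EE N^2\leq6K4^k\,\Pi$, where $\Pi$ is the expected number of $e$
with origin $x\in B(2R)$ such that $e_*$ and $e$ are both marked. For such a pair, let
$j<k$ be maximal with $H_j\cap H_j(e)=\emptyset$, where $H_0=\emptyset$, and write
$s=s_{j+1}$. The hulls $\Bh(s)$ and $\Bh(x,s)$ intersect. So either the two balls
intersect, or one centre lies in the other hull. In all cases $\rho\in\Bh(x,2s)$ or
$x\in\Bh(2s)$. By mass transport the two alternatives contribute equally, and we
consider the first. For $j=0$ its contribution is at most
$\EE\vol\Bh(2s_1)\leq Cs_1^4$.

For $j\geq1$, let $Y_j$ be the number of $e$ such that $H_j(e)$ misses $H_j$, the
event $W_e(1,j)$ occurs, and $\Bh(x,2s)$ meets $H_j$. This is a function of $U_j$ and
the colours outside $H_j$. Indeed, neither the exploration from $e$ nor the growing
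hull around $x$ depends on the inside of $\Gamma_j$ until it touches or encloses
$\Gamma_j$. Hence $Y_j$ is independent of $W(1,j)$ and $r_j$, and the contribution of
$j$ is at most $a_j\EE Y_j$.

As $s\geq K2^{j/2}$, the event $\{r_j+1\leq s\}$ has probability at least $\frac12$.
On this event, each $e$ counted by $Y_j$ satisfies
$\rho\in\Bh(x,3s)\setminus H_j(e)$. By independence and mass transport,
\[
\EE Y_j\leq2\,\EE\big[\vol(\Bh(3s)\setminus H_j);\ W(1,j)\big].
\]
Let $A$ be the hull of the $3s$-neighbourhood of $\Gamma_j$, with $H_j$ removed. It
is a function of $U_j$, it contains $\Bh(3s)\setminus H_j$, and it lies in $\Bh(4s)$
when $r_j+1\leq s$. So
\[
\EE Y_j\leq2a_j\EE\vol A\leq4a_j\EE\vol\Bh(4s)\leq Ca_js^4.
\]
Since $a_1=1$, \eqref{record} now gives
\[
\Pi\leq C\sum_{j=1}^{k}a_j^2s_j^4
\leq C4^ka_k^2\sum_{j\leq k}2^{-2(k-j)/3}\leq C4^ka_k^2.\qedhere
\]
\end{proof}

We next make this event local, so that different scales give independent trials. Let
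$k$ be a large record, $L=\lceil\sqrt k\rceil$, $\Gamma^-=\Gamma_{k-2L}$ and
$\Gamma^+=\Gamma_{k+L}$. In the following definition, paths and distances are taken in
the union of $\cA_{k-2L},\dots,\cA_{k+L-1}$. Call $v\in H_{k+L}\setminus H_{k-L}$
\emph{useful} if $d(v,\Gamma^-)\leq R$, and a white path avoiding $\Gamma^-$ joins $v$
either
\begin{enumerate}
\item to a neighbour of $\Gamma^-$, or
\item to a vertex from which $\Gamma^+$ can be reached while staying further than $4R$
from $\Gamma^-$.
\end{enumerate}
Let $F_k$ be the increasing event that there are at least $4^ka_k/k^3$ useful
vertices.

We claim that $\PP(F_k)\geq c$. With probability tending to $1$, the
bounds~\eqref{as1} hold for all $j\geq k-2L$, we have $|H_{k-L}|<4^k/k$, and all degrees
in $B(R)$ are at most $k^2$. The last statement uses mass transport and the exponential
tail of the root degree~\cite[Section~4]{as}. Assume all this, and let $x$ be as in
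Lemma~\ref{second}. The ball $B(x,\delta R)$ misses $\Gamma_{k-L}$ and is too large to
lie in $H_{k-L}$, so $x\notin H_{k-L}$. There is a white path from $x$ leaving
$\Bh(7R)$. Stopping it when it first becomes adjacent to $\Gamma^-$ or leaves $\Bh(5R)$
shows that $x$ is useful. This proves the claim.

It follows that $P(F_k)\geq c/2$ with probability at least $c/2$. This event depends
only on $\cA_{k-2L},\dots,\cA_{k+L-1}$. We can choose $c\eta\sqrt{k_0}$ records in
$[k_0,(1+\eta)k_0]$ for which these windows are disjoint. By the Borel--Cantelli lemma,
almost surely for all large $k_0$, one of them satisfies $P(F_k)\geq c/2$.

Take this $k$, and let $R'$ be a power of two within a factor $2$ of $2^{k/2-3L/4}$.
By~\eqref{sandwich} and~\eqref{as1}, the white path of a useful vertex spans $[R',2R']$
in case (1) and $[2R,4R]$ in case (2). So if $G(R')$ and $G(2R)$ occur and $\cC$ spans
$[0,4R]$, then every useful vertex belongs to $\cC$. By Harris' inequality, \eqref{as2}
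and~\eqref{hullarm},
\[
P(|\cC|\geq4^ka_k/k^3)\geq\tfrac c2\,\pi(0,4R)\,2^{-X(R')-X(2R)}=2^{-5k/16+o(k)}.
\]
Since $4^ka_k/k^3=2^{7k/4+o(k)}$ and $\eta$ is arbitrary, \eqref{size} follows. \qed

\subsection{Proof of (\ref{theta})}

We show that percolation with $p=\frac12+\eps$ looks critical up to perimeter
$\eps^{-2}$, that is, up to distance $\eps^{-1}$, and supercritical beyond. Fix a small
$\eta>0$.

We use Angel's exploration~\cite{angel} in $U_j$, regarding $\Gamma_j$ as white. The
boundary always consists of a white arc and a possibly empty black arc. If both are
present we peel the edge with white left end and black right end, and if the boundary is
all white we peel any edge. We stop when it is all black. Every white boundary vertex is
joined to $\Gamma_j$ by a white path.

\begin{lemma}\label{above}
Let $p=\frac12+\eps$ with $\eps=2^{-(1/2-\eta)j}$. Except with annealed probability
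$C2^{-\eta j/2}$, some neighbour of $\Gamma_j$ lies in an infinite white cluster.
\end{lemma}

\begin{proof}
Let $\ell_n$ be the perimeter and $b_n$ the length of the black arc after $n$ steps. We
must bound the probability that $b_n=\ell_n$ for some $n$. The process $1/g(\ell_n)$ is a
supermartingale. Together with Lemma~\ref{upper} this shows that, except with probability
$C2^{-\eta j/2}$, for every $i\geq j$ the perimeter stays above $2^{(1-\eta)i}$ after its
first visit to $2^i$, and reaches $2^{i+1}$ within $4^i$ steps.

Let $K=A\eps^{-2}$, with $A$ a large constant. Let $\Delta_n$ equal $1$ if step $n$ finds
a new black vertex, $-k$ if it swallows $k\leq K$ vertices to the right, and $0$
otherwise. Then $b_n\leq(b_{n-1}+\Delta_n)^+$. While the perimeter exceeds
$2^{(1-\eta)j}\geq2K$, \eqref{qs} shows that the conditional mean of $\Delta_n$ is at most
$-\frac23\eps+CK^{-1/2}\leq-\frac13\eps$, and its second moment is at most $CK^{1/2}$. As
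$e^x\leq1+x+x^2$ for $x\leq1$, the process $\exp(c\eps^2\sum_{n'\leq n}\Delta_{n'})$ is a
supermartingale during this time, for a small $c>0$.

Suppose that $b_n=\ell_n$ between the first visits to $2^i$ and $2^{i+1}$. Then some sum of
consecutive $\Delta$'s, starting in the first $4^i$ steps, is at least $2^{(1-\eta)i}$. By
the maximal inequality this has probability at most
$4^i\exp(-c\eps^22^{(1-\eta)i})\leq4^i\exp(-c2^{\eta i})$. Now sum over $i\geq j$.
\end{proof}

By the Markov and Borel--Cantelli lemmas, almost surely for all large $j$ the event in
Lemma~\ref{above} has quenched probability at least $\frac12$. Let $R$ be a power of two in
$[r_j+2,2r_j+4]$. On $G(R)$, this infinite cluster contains every white path spanning
$[0,2R]$. By Harris' inequality and monotonicity in $p$,
\[
P_{1/2+2^{-(1/2-\eta)j}}(|\cC|=\oo)\geq\tfrac12\pi(0,2R)2^{-X(R)}=2^{-5j/16+o(j)}.
\]
Letting $\eta\to0$ gives the lower bound in~\eqref{theta}.

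\begin{lemma}\label{below}
Let $p_j=\frac12+\eps$ with $\eps=2^{-(1/2+\eta)j}$. For fixed $n$, as $j\to\oo$,
\[
\big(P_{p_j}(W(j,j+n+1))-P_{1/2}(W(j,j+n))\big)^+\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
Let $\omega$ be a critical colouring. Obtain a colouring $\omega'$ with parameter $p_j$ by
turning each black vertex white with probability $2\eps$. It suffices to show that, with
annealed probability tending to $1$, if $W(j,j+n)$ fails for $\omega$ then $W(j,j+n+1)$
fails for $\omega'$.

Run Angel's exploration for $\omega$. If $W(j,j+n)$ fails, it stays inside $\Gamma_{j+n}$
and stops at an $\omega$-black cycle $\sigma\se H_{j+n}\setminus H_j$, of length $m$ say.
On this event $m/2^j$ is tight in $(0,\oo)$. The lower bound comes from the supermartingale
$1/g(\ell)$. For the upper bound, any peeling which reaches perimeter $2^{j+s}$ has revealed
a number of vertices distributed as $|H_{j+s}|$. For large $s$ this exceeds $|H_{j+n}|$ with
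probability close to $1$, by Lemmas~\ref{upper} and~\ref{good}. We therefore condition on
the exploration and assume that $m\asymp2^j$. Outside $\sigma$ we then have a fresh {\uipt}
of the $m$-gon. From now on colours refer to $\omega'$. With high probability at most
$N=m^{1/2-\eta/2}$ vertices of $\sigma$ are white.

We remove these vertices from the boundary in at most $N$ rounds. A round starts at an edge
whose left end $v$ is white. After finding a new white vertex we peel the edge to its right,
after a new black vertex the edge to its left, and after swallowing we peel the new edge.
The \emph{left walk} starts at $1$, gains $1$ for each new white vertex, and loses the
number of vertices swallowed on the left. The round ends at the first time $\zeta$ when this
walk is at most $0$. By then $v$ and all white vertices found in the round have left the
boundary. The \emph{right walk} is defined likewise, using black vertices and the right side.
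The number of new boundary vertices that the round leaves behind is at most the largest
increment of the right walk over a subinterval of the round.

We estimate these quantities for free peeling, in which the rounds are i.i.d. The left walk
has increments at most $1$, with mean $\frac23\eps$. Let $S_t$ be the sum of $t$ of them. By
the ballot theorem~\cite{takacs},
\[
\tfrac23p_j\,\PP(\zeta\geq t)=\PP(S_1>0,\dots,S_t>0)=\EE S_t^+/t\leq C(t^{-1/3}+\eps).
\]
Let $t_*=m^{3/2-\eta}$, so that $\eps\leq t_*^{-1/3}$. Since $Nt_*^{-1/3}\to0$, with high
probability all rounds are shorter than $t_*$. Moreover
\begin{align*}
N\,\EE(\zeta\wedge t_*)&\leq CNt_*^{2/3}=o(m^{3/2}),\\
N\,\EE(\zeta\wedge t_*)^{2/3}&\leq CNt_*^{1/3}=Cm^{1-5\eta/6}.
\end{align*}
An increment $\Delta$ of the right walk has non-positive mean, and by~\eqref{qs} it
satisfies $\EE e^{\lambda\Delta}\leq\exp(C\lambda^{3/2})$ for $0\leq\lambda\leq1$. So with
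high probability, during the first $m^{3/2}$ steps, the right walk gains at most
$t^{2/3}\log^2m$ over every interval of length $t$. Altogether, with high probability the
rounds take $o(m^{3/2})$ steps and leave $o(m)$ new vertices on the boundary. By
Lemma~\ref{coupling} the same holds in the {\uipt}, and the final perimeter is $m+o(m)$.

The final boundary $\sigma'$ is black, and each of its vertices is within $o(m)$ steps along
$\sigma'$ of a vertex of $\sigma$. Apply Lemma~\ref{good}(2) to the unrevealed triangulation.
It shows that $\sigma'$ lies within distance $o(2^{j/2})$ of $\sigma\se H_{j+n}$. By
Lemma~\ref{good}(1) this is less than $w_{j+n}$ with high probability. Then $\sigma'$ lies
strictly between $\Gamma_j$ and $\Gamma_{j+n+1}$ and separates them, as required.
\end{proof}

By Lemma~\ref{below}, Lemma~\ref{mean} and~\eqref{conc}, we may fix $n$ so that, for all
large $j$, with probability at least $1-\eta$,
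\begin{equation}\label{block}
P_{p_j}(W(j,j+n))\leq2^{-(5/16-\eta)n}.
\end{equation}
As $j$ runs through the multiples of $n$, the events~\eqref{block} are independent. So almost
surely they hold with lower density at least $1-\eta$. The corresponding events $W(j,j+n)$
depend on disjoint sets of colours, and all of them occur if $\cC$ is infinite. Since
$p_k\leq p_j$ for $j\leq k$, almost surely for large $k$,
\[
P_{p_k}(|\cC|=\oo)\leq\prod_{j\leq k,\ n\mid j}P_{p_j}(W(j,j+n))
\leq2^{-(5/16-\eta)(1-2\eta)k}.
\]
Recall that $p_k-\frac12=2^{-(1/2+\eta)k}$ and let $\eta\to0$. This gives the upper bound
in~\eqref{theta}, and completes the proof of Theorem~\ref{main}. \qed

\section{Outlook}

Our results are limited to triangulations. We expect the same exponents for site percolation
on the uniform infinite planar quadrangulation. The main missing ingredient is an analogue of
Theorem~\ref{HS}.

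The heuristic in Remark~\ref{heuristic} suggests two further statements, which we have not
proved. The first is that, for $s>0$,
\[
\EE\big[\pi(0,r)^s\big]=r^{1-\sqrt{1+5s/4}+o(1)}.
\]
This interpolates between the annealed exponent at $s=1$ and the quenched exponent as
$s\to0$. The second concerns half-planar maps, where the Euclidean boundary exponent
$\frac13$ should give a quenched one-arm exponent $2$. In the setting of~\cite{bs,richier}
this predicts that the percolation probability is $(p-\frac59)^{2+o(1)}$ on almost every
quadrangulation, although the annealed exponent found in~\cite{ac} for half-planar models is
$1$. There the peeling process has no perimeter at whose hitting times it regenerates, so a
substitute for our independent annuli would be needed.

\end{document}
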